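\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}

\title{Theta functions and the Zarankiewicz problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $z(m,n;s,t)$ be the maximum number of ones in an $m\times n$ zero-one matrix with no all-one $s\times t$ submatrix. Conlon asked whether the K\H{o}v\'ari--S\'os--Tur\'an bound is tight for all $m\le n^{t/s}$. For fixed $s\ge 3$, earlier constructions reach only $m\le n^{O(\sqrt t)}$. We prove tightness for all $m\le n^{c_st}$, where the exponent has the best possible order in $t$. The construction uses theta functions on a very general abelian variety. For $m=n$, we also reduce the value of $t$ needed for tightness from $(3+o(1))^s$ to $(2+o(1))^s$.
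\end{abstract}

\maketitle

\section{Introduction}

Consider a bipartite graph with parts $U$ and $V$, of orders $m$ and $n$, in which no $s$ vertices of $U$ have $t$ common neighbours in $V$. The problem of Zarankiewicz~\cite{Z51} is to estimate $z(m,n;s,t)$, the largest number of edges that such a graph can have. We treat $s$ and $t$ as fixed and allow implied constants to depend on them.

The theorem of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST54} can be applied from either side, giving
\[z(m,n;s,t)=O(mn^{1-1/s}+n)\qquad\text{and}\qquad z(m,n;s,t)=O(nm^{1-1/t}+m).\]
The second estimate shows that the first cannot be sharp when $m$ is much larger than $n^{t/s}$. Conlon~\cite{Con} asked whether this is the only obstruction.

\begin{question}[Conlon]\label{qn:main}
Let $2\le s\le t$. Does the bound
\begin{equation}\label{eq:tight}
z(m,n;s,t)=\Omega(mn^{1-1/s})
\end{equation}
hold for all $m\le n^{t/s}$?
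\end{question}

For $s=2$, the answer is yes, by a theorem of Alon, Mellinger, Mubayi and Verstra\"ete~\cite{AMMV12}. For larger $s$, Alon, R\'onyai and Szab\'o~\cite{ARSz}, building on the norm graphs of~\cite{KRSz}, proved \eqref{eq:tight} for $t>s!$ and $m\le n^{1+1/s}$. Ranges that grow with $t$ have come from the random algebraic method~\cite{BBK,B15}. Conlon~\cite{Con} proved \eqref{eq:tight} for
\[\log_n m\le \frac{t^{1/(s-1)}}{s(s-1)},\]
Bukh~\cite{B24} proved it for $\log_n m\le c_st^{1/(1+2\log s)}$, and Chen, Liu, Yang and Ye~\cite{CLYY} proved it for $\log_n m\le c_st^{1/(2+\log s-1/(s+1))}$ and $t$ large. To our knowledge, these are the best results available. For $s\ge3$, the power of $t$ in each of them is at most $1/2$, and it tends to zero as $s$ grows. Our main result raises this power to $1$ for every $s$.

\begin{theorem}\label{thm:main}
Fix $3\le s\le t$ and put
\[N=\left\lfloor\frac{t-1}{(s-1)!}\right\rfloor,\qquad K=\max\left\{\left\lfloor \frac{N}{2^{s-1}}\right\rfloor,\ N-(s-1)N^{1-1/(s-1)}\right\}.\]
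Then $z(m,n;s,t)=\Omega(mn^{1-1/s})$ for all $m\le n^{K/(s(s-1))}$. In particular, this bound holds whenever
\[\log_n m\le \frac{t}{2^s(s-1)\,s!}\qquad\text{or}\qquad \log_n m\le (1-o(1))\frac{t}{(s-1)\,s!},\]
where the $o(1)$ term tends to zero as $t\to\infty$ with $s$ fixed.
\end{theorem}

The largest exponent $\alpha$ for which \eqref{eq:tight} holds up to $m=n^\alpha$ is therefore $\Theta_s(t)$. We do not obtain the constant $1/s$, so Question~\ref{qn:main} itself remains open. For $s=3$, we come within a factor of about $3$.

\begin{theorem}\label{thm:three}
For any fixed $t\ge 5$ and any $m\le n^{(t-4)/9}$, we have $z(m,n;3,t)=\Omega(mn^{2/3})$.
\end{theorem}

Theorem~\ref{thm:main} has no content until $t$ is about $s!$. When $t$ is only exponential in $s$, Bukh~\cite[Theorem~2(a)]{B24} proved \eqref{eq:tight} for $t\ge(k+o(1))^s$ and $\log_n m\le s^{k-2-o(1)}$, where $k\ge3$ is a fixed integer. His threshold $(3+o(1))^s$ for $m=n$ also appears in~\cite{CLYY}. A separate and shorter argument gains a factor of $s$ in this range.

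\begin{theorem}\label{thm:small}
For every integer $k\ge2$ and every $\varepsilon>0$, there is $s_0$ such that \eqref{eq:tight} holds whenever $s\ge s_0$, $t\ge(k+\varepsilon)^s$ and $\log_n m\le s^{k-1-\varepsilon}$. In particular, $z(n,n;s,t)=\Theta(n^{2-1/s})$ for $t\ge(2+o(1))^s$.
\end{theorem}

As in~\cite{Con}, the neighbourhoods in our constructions are graphs of functions on a variety of dimension $s-1$. B\'ezout's theorem bounds the number of common neighbours of $s$ vertices, unless their functions agree along a curve. The size of $U$ is then governed by the number of linear conditions that a curve imposes on the functions. For polynomials of degree $d$, B\'ezout's bound is $d^{s-1}$, while a line imposes only $d+1$ conditions. We use instead an $N$-dimensional space of theta functions, for which B\'ezout's bound is $(s-1)!\,N$ and every curve imposes $(1-o(1))N$ conditions.

\section{Theta functions and curves}\label{sec:theta}

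In this section, $r\ge2$ and $N\ge1$ are fixed and we work over $\CC$. We say that a subvariety \emph{imposes $k$ conditions} on a vector space of sections if the sections vanishing on it form a subspace of codimension $k$. The facts in the next two paragraphs are standard and may be found in~\cite{BL}.

Let $A=\CC^r/\Lambda$ be an abelian variety. We use the same letter for a point of $\CC^r$ and its image in $A$. Integral cohomology classes on $A$ are the integer-valued alternating forms on $\Lambda$. The sections of a line bundle are represented by \emph{theta functions}, that is, entire functions with $\theta(z+\lambda)=e_\lambda(z)\theta(z)$ for all $\lambda\in\Lambda$, where each multiplier $e_\lambda$ is the exponential of an affine function determined by the bundle. An ample line bundle $L$ with first Chern class $E$ has \emph{type $(1,\dots,1,N)$} if $\Lambda$ has a basis $\lambda_1,\mu_1,\dots,\lambda_r,\mu_r$ with
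\[E(\lambda_i,\mu_j)=d_i\delta_{ij},\qquad E(\lambda_i,\lambda_j)=E(\mu_i,\mu_j)=0,\qquad (d_1,\dots,d_r)=(1,\dots,1,N).\]
In this case, $\dim H^0(A,L)=N$ and the self-intersection number $(L^r)$ is $r!\,N$.

Write $L_x$ for the pullback of $L$ under translation by $x$ and let $\Lambda'\supseteq\Lambda$ be the lattice generated by the vectors $\lambda_i/d_i$ and $\mu_i/d_i$. Then $L_x\cong L_y$ if and only if $x-y\in\Lambda'$. Hence, if $\Theta=(\theta_1,\dots,\theta_N)$ lists a basis of $H^0(A,L)$, then for each $v\in\Lambda'$ there are an invertible matrix $P_v$ and a nowhere vanishing entire function $h_v$ such that
\begin{equation}\label{eq:symmetry}
\Theta(z+v)=h_v(z)\,P_v\,\Theta(z).
\end{equation}
Put $A'=\CC^r/\Lambda'$. The map $A\to A'$ is an unramified Galois cover, so every $\Lambda'$-invariant divisor on $A$ is the pullback of a divisor on $A'$. This map also identifies the rational cohomology of $A'$ with that of $A$. The form $M=NE$ is integral on $\Lambda'$ and is an ample class on $A'$.

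We need the following theorem of Mattuck~\cite{Mat} (see also~\cite[Section~17.4]{BL}), whose conclusion holds for a very general pair $(A,L)$.

\begin{lemma}[Mattuck]\label{lem:mattuck}
There is an abelian variety $A$ of dimension $r$ with an ample line bundle $L$ of type $(1,\dots,1,N)$ such that, for every $c$, each Hodge class in $H^{2c}(A,\QQ)$ is a rational multiple of $E^c$.
\end{lemma}

Fix such a pair for the rest of the section. Integrality now forces all subvarieties to have large degree. This observation is well known and underlies, for example, the work of Debarre~\cite{Deb} and Koll\'ar (see~\cite{DHS}) on degrees of curves. Degrees on $A'$ are taken with respect to $M$.

\begin{lemma}\label{lem:degree}
The class of a nonzero effective divisor is a positive integer multiple of $E$ on $A$ and a positive integer multiple of $M$ on $A'$. Moreover, every irreducible subvariety $Z\subset A'$ of codimension $c\ge1$ satisfies
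\[\deg Z\ge \frac{(M^r)}{c!\,N^{c-1}}.\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:mattuck}, the class of $Z$ is $\kappa M^c$ for some $\kappa\in\QQ$, and $\kappa>0$ since $\deg Z=\kappa(M^r)$. The values of $M$ on the pairs $(\lambda_i/d_i,\mu_i/d_i)$ are $N,\dots,N,1$. Evaluating on $c$ of these pairs, including the last, shows that $\kappa\, c!\,N^{c-1}$ is an integer. This proves both claims about $A'$. The claim about $A$ follows in the same way from $E(\lambda_1,\mu_1)=1$.
\end{proof}

The next lemma says that no nonzero section of $L$ vanishes on a general translate of a given curve. Its proof is a concrete form of a slope argument for the Fourier--Mukai transform of $L$, whose stability goes back to Mukai~\cite{Muk}.

\begin{lemma}\label{lem:translate}
For every irreducible curve $C\subset A$, there are points $x_1,\dots,x_N$ on $C$ such that the function
\[\delta(a)=\det\big(\theta_i(x_j+a)\big)_{1\le i,j\le N}\]
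is not identically zero.
\end{lemma}

\begin{proof}
Let $k\ge1$ be the maximum, over all $a$, of the dimension of the span of $\{\Theta(x+a):x\in C\}$. We must show that $k=N$, so suppose that $k<N$. Choose a tuple $\mathbf x=(x_1,\dots,x_k)$ of points on $C$ for which
\[\omega_{\mathbf x}(a)=\Theta(x_1+a)\wedge\dots\wedge\Theta(x_k+a)\]
is not identically zero. As functions of $a$, the coordinates of $\omega_{\mathbf x}$ are sections of the line bundle $L_{\mathbf x}=L_{x_1}\otimes\dots\otimes L_{x_k}$, whose class is $kE$.

Let $D$ be the largest effective divisor contained in the divisor of every nonzero coordinate. By \eqref{eq:symmetry}, replacing $a$ with $a+v$ for $v\in\Lambda'$ changes $\omega_{\mathbf x}$ by an invertible constant matrix and a nowhere vanishing factor. Thus $D$ is $\Lambda'$-invariant and descends to $A'$. If $D\neq0$, Lemma~\ref{lem:degree} shows that its class is a positive integer multiple of $NE$. This is impossible, as $D$ is contained in an effective divisor of class $kE$. Therefore, the zero set of $\omega_{\mathbf x}$ has codimension at least two.

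Now let $\mathbf y=(y_1,x_2,\dots,x_k)$, where $y_1\neq x_1$ is a point on $C$ close to $x_1$. By continuity, $\omega_{\mathbf y}$ is not identically zero, so its zero set also has codimension at least two. Wherever $\omega_{\mathbf x}(a)$ and $\omega_{\mathbf y}(a)$ are both nonzero, the maximality of $k$ implies that they represent the same subspace of $\CC^N$, so they are proportional. Their ratio trivialises $L_{\mathbf x}\otimes L_{\mathbf y}^{-1}$ outside a closed set of codimension at least two, and hence on all of $A$. It follows that $L_{x_1}\cong L_{y_1}$, so $x_1-y_1\in\Lambda'$. For $y_1$ close enough to $x_1$, this contradicts the discreteness of $\Lambda'$.
\end{proof}

To pass from a general translate of $C$ to $C$ itself, we bound the order of vanishing of $\delta$. Differentiating a section and then applying B\'ezout's theorem is a technique from the theory of zero estimates~\cite{Phi}, which Nakamaye~\cite{Nak} applied to Seshadri constants on abelian varieties. Below, $\mult_Z D$ denotes the multiplicity of $D$ at a general point of $Z$.

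\begin{lemma}\label{lem:mult}
Let $D$ be an effective divisor of class $M$ on $A'$ and put $\tau=N^{1-1/r}$. Then $\mult_Z D\le c\tau$ for every irreducible subvariety $Z\subseteq A'$ of codimension $c$.
\end{lemma}

\begin{proof}
We use induction on $c$, the case $c=0$ being trivial. Suppose that $Z$ has codimension $c\ge1$ and that $\nu=\mult_ZD>c\tau$. By the induction hypothesis, for $0\le i<c$, the closed set
\[\Sigma_i=\{z\in A':\mult_zD>i\tau\}\]
has codimension at least $i+1$.

Let $f$ be a theta function on $A'$ with divisor $D$ and let $\ell$ be a positive integer. Pick $z_0\in Z$ and then $a\in\CC^r$ with $f(z_0-(\ell+1)a)\ne0$. The Zariski open set $\Omega=\{z:f(z-\ell a)\neq0\}$ then meets $Z-a$. The multipliers of $f$ satisfy $e_\lambda(z+u)^\ell e_\lambda(z-\ell u)=e_\lambda(z)^{\ell+1}$ for all $u$. Hence, for every multi-index $\beta$,
\[G_\beta(z)=\partial_u^\beta\big[f(z+u)^\ell f(z-\ell u)\big]\Big|_{u=a}\]
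is a section of $\mathcal O(D)^{\otimes(\ell+1)}$. Put $\varphi(z)=f(z+a)^\ell$. By the Leibniz rule, $G_\beta$ equals $f(z-\ell a)\,\partial^\beta\varphi$ plus a combination, with holomorphic coefficients, of derivatives of $\varphi$ of order less than $|\beta|$. Writing $W_i$ for the span of the $G_\beta$ with $|\beta|\le \ell i\tau$, we draw two conclusions for each $0\le i<c$:
\begin{itemize}
\item the common zero set of $W_i$ in $\Omega$ is $\Omega\cap(\Sigma_i-a)$, which has codimension at least $i+1$;
\item every element of $W_i$ vanishes to order at least $\ell(\nu-i\tau)>0$ along $Z-a$.
\end{itemize}

By the first of these, we may successively choose $F_i\in W_i$, for $i=0,\dots,c-1$, so that $F_i$ does not vanish identically on any component of $\Omega\cap\{F_0=\dots=F_{i-1}=0\}$. Intersect the divisors of $F_0,\dots,F_{c-1}$ one at a time, discarding after each step the components that miss $\Omega$. Each step multiplies the degree by at most $\ell+1$, so we obtain an effective cycle of codimension $c$ and degree at most $(\ell+1)^c(M^r)$.

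The multiplicity of a proper intersection of divisors is at least the product of their multiplicities (apply~\cite[Corollary~12.4]{Ful} on a general transversal slice). By the second conclusion, our cycle therefore contains $Z-a$ with multiplicity at least $\ell^c\prod_{i<c}(\nu-i\tau)$. Since $N^{c-1}\le\tau^c$, Lemma~\ref{lem:degree} gives $\deg(Z-a)\ge(M^r)/(c!\,\tau^c)$. Comparing degrees, we find that
\[\prod_{i=0}^{c-1}(\nu-i\tau)\le\Big(1+\frac1\ell\Big)^c\,c!\,\tau^c.\]
Letting $\ell\to\infty$ bounds the product by $c!\,\tau^c$. But $\nu-i\tau>(c-i)\tau$ for every $i$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:curves}
Every irreducible curve $C\subset A$ imposes at least $N$ conditions on $H^0(A,L^{\otimes2})$ and at least $N-rN^{1-1/r}$ conditions on $H^0(A,L)$.
\end{corollary}

\begin{proof}
Take $x_1,\dots,x_N$ and $\delta$ from Lemma~\ref{lem:translate} and choose $a$ with $\delta(a)\prod_j\theta_1(x_j-a)\ne0$. The $N$ functions $z\mapsto\theta_i(z+a)\theta_1(z-a)$ are sections of $L^{\otimes2}$, and the matrix of their values at $x_1,\dots,x_N$ is invertible. This proves the first claim.

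For the second, suppose that $C$ imposes $k$ conditions on $H^0(A,L)$. Then the matrix $(\theta_i(x_j))$ has rank at most $k$, so $\delta$ vanishes to order at least $N-k$ at $a=0$. On the other hand, $\delta$ is a nonzero section of $L_{x_1}\otimes\dots\otimes L_{x_N}$, which has class $NE$, and its divisor is $\Lambda'$-invariant by \eqref{eq:symmetry}. This divisor is thus the pullback of a divisor of class $M$ on $A'$. Applying Lemma~\ref{lem:mult} to the point $0$ gives $N-k\le rN^{1-1/r}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

From now on, $r=s-1$. We first explain how to turn a complex variety into a graph. Let $Y$ be a smooth irreducible complex projective variety of dimension $r$, let $L$ be an ample line bundle on $Y$ and let $\sigma_1,\dots,\sigma_b$ be sections of $L$. For $w\in\CC^b$, write $\sigma_w$ for the linear combination of the $\sigma_i$ with coefficient vector $w$. We call $(w_1,\dots,w_r)\in(\CC^b)^r$ \emph{bad} if $\sigma_{w_1},\dots,\sigma_{w_r}$ have infinitely many common zeros. By the semicontinuity of fibre dimension, the set $B$ of bad tuples is Zariski closed. Implied constants below may depend on these data, which will always be chosen in terms of $s$ and $t$.

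\begin{lemma}\label{lem:reduce}
There is a set $\mathcal P$ of primes, meeting $[x,2x]$ for all large $x$, with the following property. For each $p\in\mathcal P$, there are a set $X$ of size $(1+o(1))p^r$, a linear map $w\mapsto f_w$ from $\FF_p^b$ to the space of functions $X\to\FF_p$, and a set $B_p\subseteq(\FF_p^b)^r$ such that:
\begin{enumerate}
\item[(a)] if $(w_1,\dots,w_r)\notin B_p$, then $f_{w_1},\dots,f_{w_r}$ have at most $(L^r)$ common zeros;
\item[(b)] $|B_p|=O(p^{\dim B})$;
\item[(c)] if every tuple in $B$ is linearly dependent, then so is every tuple in $B_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the usual spreading-out argument~\cite[Sections~8--9]{EGA}, there is a finitely generated subring $R\subset\CC$ over which our data have a model. This consists of a smooth projective morphism $\mathcal Y\to\Spec R$ with geometrically irreducible fibres of dimension $r$, a relatively ample line bundle $\mathcal L$ and sections of $\mathcal L$ extending the $\sigma_i$. By flatness, $\mathcal L$ has self-intersection number $(L^r)$ on every fibre.

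Let $\mathcal B\subseteq\mathbb A^{br}_R$ be the closed set over which the common zero scheme of $\sigma_{w_1},\dots,\sigma_{w_r}$ has positive-dimensional fibre. Its base change to $\CC$ is $B$. After inverting a nonzero element of $R$, we may assume that every fibre of $\mathcal B\to\Spec R$ has dimension at most $\dim B$. Under the hypothesis of (c), Chevalley's theorem lets us also assume that the $r\times r$ minors of $(w_1,\dots,w_r)$ vanish on $\mathcal B$.

By the Nullstellensatz, there is a homomorphism $R\to\mathcal O_F[1/e]$ for some number field $F$ and positive integer $e$. Let $\mathcal P$ consist of the primes that do not divide $e$ and are norms of prime ideals of $\mathcal O_F$. Landau's prime ideal theorem~\cite{Lan} says that $(1+o(1))x/\log x$ prime ideals have norm at most $x$. Only $O(\sqrt x)$ of these norms are not prime, so $\mathcal P$ meets $[x,2x]$ for all large $x$.

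For $p\in\mathcal P$, we obtain a homomorphism $R\to\FF_p$. Let $X$ and $B_p$ be the sets of $\FF_p$-points of the corresponding fibres of $\mathcal Y$ and $\mathcal B$. After choosing a basis for the fibre of $\mathcal L$ at each point of $X$, every section $\sigma_w$ with $w\in\FF_p^b$ becomes a function $f_w\colon X\to\FF_p$. All the varieties involved are defined by a bounded number of equations of bounded degree, so the estimates for $|X|$ and $|B_p|$ follow from the bounds of Lang and Weil~\cite{LW}. Part (a) is B\'ezout's theorem, and (c) holds by the choice of $R$.
\end{proof}

\begin{lemma}\label{lem:graph}
Suppose that $t>(L^r)$ and that $B$ has codimension at least $K>0$. Then \eqref{eq:tight} holds for all $m\le n^{K/(s(s-1))}$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Choose $p\in\mathcal P$ with $n^{1/s}/4\le p\le n^{1/s}/2$ and put $V=X\times\FF_p$, so that $|V|\le n$. A vertex with label $w\in\FF_p^b$ will be joined to the points $(x,f_w(x))$ with $x\in X$, giving it degree $|X|=\Omega(n^{1-1/s})$. The common neighbours of $s$ vertices with labels $w_0,\dots,w_r$ correspond to the common zeros of $f_{w_1-w_0},\dots,f_{w_r-w_0}$. There are thus fewer than $t$ of them unless
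\begin{equation}\label{eq:bad}
(w_1-w_0,\dots,w_r-w_0)\in B_p.
\end{equation}

Take $m_0=\lfloor\gamma p^{K/r}\rfloor$ ordered vertices, where $\gamma>0$ is a small constant, and label them independently and uniformly at random. Any $s$ of them, taken in order, satisfy \eqref{eq:bad} with probability $O(p^{-K})$. The expected number of such $s$-sets is $O(m_0^sp^{-K})$, which is at most $m_0/2$ if $\gamma$ is small enough. Fix a labelling with at most $m_0/2$ such sets and delete one vertex from each. This leaves a set $U$ of $\Omega(n^{K/(s(s-1))})$ vertices, no $s$ of which have $t$ common neighbours. Keeping $\min\{m,|U|\}=\Omega(m)$ of them and padding both parts with isolated vertices proves \eqref{eq:tight}.
\end{proof}

The next lemma is the dimension-counting form of an argument used in~\cite{BBK,Con,B24}.

\begin{lemma}\label{lem:codim}
Suppose that $\sigma_1,\dots,\sigma_b$ is a basis of $H^0(Y,L)$ and that every irreducible curve in $Y$ imposes at least $K$ conditions on $H^0(Y,L)$. Then $B$ has codimension at least $K$.
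\end{lemma}

\begin{proof}
Given a bad tuple, let $j$ be the first index for which the common zero set of $\sigma_{w_1},\dots,\sigma_{w_j}$ has dimension greater than $r-j$. Then $\sigma_{w_j}$ vanishes on a component of dimension $r-j+1\ge1$ of the common zero set of the preceding sections. There are finitely many such components and each contains a curve. Once $w_1,\dots,w_{j-1}$ are fixed, $w_j$ is therefore confined to finitely many subspaces of codimension at least $K$. Hence, for each $j$, the bad tuples with first index $j$ form a constructible set of codimension at least $K$.
\end{proof}

We now prove Theorem~\ref{thm:main}. We may assume that $K>0$, since otherwise $m=1$. If $K=N-rN^{1-1/r}$, take $(A,L)$ of type $(1,\dots,1,N)$ from Lemma~\ref{lem:mattuck}. Then $(L^r)=r!\,N<t$ and, by Corollary~\ref{cor:curves}, every curve imposes at least $K$ conditions on $H^0(A,L)$. If instead $K=\lfloor N/2^r\rfloor$, take $(A,L)$ of type $(1,\dots,1,K)$ and use the bundle $L^{\otimes2}$. Its self-intersection number is $2^rr!\,K<t$, and again every curve imposes at least $K$ conditions on its sections. In both cases, Lemmas~\ref{lem:codim} and~\ref{lem:graph} give \eqref{eq:tight} for $m\le n^{K/(s(s-1))}$.

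It remains to check the two ranges at the end of the theorem. For fixed $s$, we have $K\ge(1-O(t^{-1/r}))\,t/r!$, which gives the second. For the first, put $Q=2^rr!$. If $t\ge2Q$, then
\[K\ge\left\lfloor\frac{t-1}{Q}\right\rfloor\ge\frac{t-Q}{Q}\ge\frac{t}{2Q},\qquad\text{so}\qquad \frac{K}{s(s-1)}\ge\frac{t}{2^s(s-1)\,s!}.\]
If $t<2Q$, the first range only contains values $m\le n^{1/s}$. For these, $m$ disjoint stars with $\lfloor n/m\rfloor$ leaves each already give \eqref{eq:tight}. \qed

\vspace{3mm}
\noindent
{\bf Remark.}
The argument with $L^{\otimes2}$ does not use Lemma~\ref{lem:mult} and needs Lemma~\ref{lem:mattuck} only for $c=1$. A range linear in $t$ thus follows from Lemma~\ref{lem:translate} and the existence of abelian varieties of Picard number one. Lemma~\ref{lem:mult} serves to remove the factor $2^s$.

\section{Proofs of Theorems~\ref{thm:three} and~\ref{thm:small}}

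When $s=3$, we can describe the bad tuples exactly and replace the random labels with explicit ones.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $r=2$ and $N=\lfloor(t-1)/2\rfloor$. Take $(A,L)$ from Lemma~\ref{lem:mattuck}, so that $(L^2)=2N<t$, and fix a basis of $H^0(A,L)$. By Lemma~\ref{lem:degree}, the divisor of any nonzero section of $L$ is reduced and irreducible. Two linearly independent sections therefore have finitely many common zeros. By Lemma~\ref{lem:reduce}(c), every pair in $B_p$ is linearly dependent, so three labels can satisfy \eqref{eq:bad} only if they are collinear.

We use a classical set with no three collinear points. If $\xi$ is a non-square in $\FF_p$, then neither $\{(x,y,x^2-\xi y^2)\}\subset\FF_p^3$ nor $\{(x,x^2)\}\subset\FF_p^2$ contains three collinear points. This property passes to Cartesian products, since the projection of a line to each factor is either constant or injective. Taking $\lfloor N/3\rfloor$ copies of the first set, together with the second if $N\equiv2\pmod 3$, gives such a set in $\FF_p^N$ of size $p^{\lfloor2N/3\rfloor}\ge p^{(t-4)/3}$. Using its points as the labels in the proof of Lemma~\ref{lem:graph}, we get $|U|=\Omega(n^{(t-4)/9})$, as required.
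\end{proof}

For Theorem~\ref{thm:small}, we follow Bukh~\cite{B24} in adding a few extra dimensions and then removing them with hypersurfaces of high degree. The new feature is that the extra dimensions form a separate factor, in which our functions also have high degree. The cheap ways for a tuple to be bad are then confined to a single fibre, where many coincidences must occur at once. We use the standard fact that a projective variety of dimension $e$ imposes at least $\binom{e+k}{k}$ conditions on forms of degree $k$, which follows by taking a finite linear projection onto $\PP^e$ (see~\cite[Lemma~6]{B24}).

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We may assume that $\varepsilon<1$. Put
\[\eta=\frac{\varepsilon}{k+2},\qquad \rho=\lceil s^{1-\eta}\rceil,\qquad T=\lfloor\rho^{k+1}/k!\rfloor.\]
Let $\mathcal F$ and $\mathcal H$ be the spaces of complex forms on $\PP^\rho\times\PP^r$ of bidegrees $(T,k)$ and $(T,T)$, respectively. Let $\widetilde B\subseteq\mathcal F^r\times\mathcal H^\rho$ be the closed set of tuples $(f_1,\dots,f_r,h_1,\dots,h_\rho)$ with infinitely many common zeros. We claim that $\widetilde B$ has codimension at least $T$.

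First consider $r$ forms $g_1,\dots,g_r$ of degree $k$ on $\PP^r$ whose common zero set has dimension at least $\rho+1$. If we impose the equations one at a time, the dimension falls by at most one at each step, so there are at least $\rho+1$ steps at which it does not fall. At such a step, the new form vanishes on one of the finitely many top-dimensional components of the current zero set, and these have dimension at least $\rho+1$. Such tuples therefore have codimension at least $(\rho+1)\binom{\rho+1+k}{k}$.

Let $B_0\subseteq\mathcal F^r$ be the set of tuples whose common zero set meets some fibre $\{x\}\times\PP^r$ in dimension at least $\rho+1$. Restriction to a fibre maps $\mathcal F$ linearly onto the forms of degree $k$, and $x$ varies in a space of dimension $\rho$. Hence $B_0$ has codimension at least
\[(\rho+1)\binom{\rho+1+k}{k}-\rho\ge\frac{\rho^{k+1}}{k!}\ge T.\]

Now take a tuple in $\widetilde B$ with $(f_1,\dots,f_r)\notin B_0$. As in Lemma~\ref{lem:codim}, there is a first index $j\le r+\rho$ such that the $j$th form vanishes on a component $Z$, of dimension $r+\rho-j+1\ge 1$, of the common zero set of the preceding forms. Suppose that $j\le r$. Then $Z$ cannot lie in a fibre, since the common zeros of $f_{j+1},\dots,f_r$ on $Z$ would have dimension at least $\rho+1$, placing $(f_1,\dots,f_r)$ in $B_0$. So the projection of $Z$ to $\PP^\rho$ has positive dimension and imposes more than $T$ conditions on forms of degree $T$. Multiplying these forms by a fixed form in the second set of variables that does not vanish on $Z$, we see that $Z$ imposes more than $T$ conditions on $\mathcal F$. If $j>r$, then one of the two projections of $Z$ has positive dimension, and the same argument shows that $Z$ imposes more than $T$ conditions on $\mathcal H$. In either case, the $j$th form is confined to finitely many subspaces of codimension more than $T$ that depend only on the preceding forms. This proves the claim.

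Choose $(h_1,\dots,h_\rho)\in\mathcal H^\rho$ general. By Bertini's theorem, its common zero set $Y$ is smooth and irreducible of dimension $r$. Let $L$ be the restriction of $\mathcal O(T,k)$ to $Y$ and let the $\sigma_i$ be the restrictions of a basis of $\mathcal F$. The set $B$ is then a general fibre of $\widetilde B\to\mathcal H^\rho$, so it has codimension at least $T$ in $\mathcal F^r$. For $s$ large, we have
\[(L^r)=T^\rho\sum_{i=0}^{\rho}\binom ri\binom{\rho}{\rho-i}T^ik^{r-i}\le k^r\,T^{2\rho}\binom{r+\rho}{\rho}=k^re^{O_k(\rho\log s)}<(k+\varepsilon)^s\le t\]
and
\[\frac{T}{s(s-1)}\ge\frac{s^{k-1-\varepsilon+\eta}}{2\,k!}\ge s^{k-1-\varepsilon}.\]
The theorem now follows from Lemma~\ref{lem:graph}.
\end{proof}

\section{Concluding remarks}

Our bounds are close to the limit of what constructions of this kind can give. Let $Y$ be a smooth projective variety of dimension $r=s-1$ over $\FF_p$ with a rational point $x$, and let $L$ be an ample line bundle with $(L^r)<t$. Suppose that $U$ is a set of sections of $L$, any $s$ of which agree at only finitely many points over $\overline{\FF}_p$. If $t\le(k+1)^r$, then
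\[|U|\le(s-1)\,p^{\binom{r+k}{k}}.\]
Otherwise, some $s$ elements of $U$ would have the same Taylor expansion at $x$ up to order $k$. Subtracting one from the others would give $r$ sections that meet at $x$ with multiplicity at least $(k+1)^r>(L^r)$, contradicting B\'ezout's theorem.

Since $n$ has order $p^s$, such a construction cannot reach an exponent larger than $\binom{r+k}{k}/s$. For fixed $s$ and large $t$, taking $k+1=\lceil t^{1/r}\rceil$ gives the limit $(1+o(1))\,t/s!$, which Theorem~\ref{thm:main} attains to within a factor of $s-1$. For $t=\lceil(k+\varepsilon)^s\rceil$ with $0<\varepsilon<1$ and $s$ large, the limit is $O_k(s^{k-1})$, which Theorem~\ref{thm:small} attains to within a factor of $O_k(s^\varepsilon)$.

A positive answer to Question~\ref{qn:main} for $s\ge3$ and large $t$ will therefore need a different way of bounding common neighbourhoods. A natural next step is to decide whether \eqref{eq:tight} holds for $\log_n m\le c_st$ with $1/c_s$ polynomial in $s$.

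\end{document}
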